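\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\hgt}{\operatorname{ht}}

\title{Sharp High-Entropy Bounds for Weighted Sums\\and Sums of Arbitrary Dilates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adding two independent copies of a discrete complex random variable of large entropy is known to gain at least half a bit, up to a vanishing error. We determine the sharp gain for every weighted sum $\lambda_0X_0+\dots+\lambda_kX_k$ of independent copies of $X$. If the ratios of the weights have transcendence degree $t$, the gain is at least $(C-o(1))H(X)^{t/(t+1)}$. The optimal $C$ is an explicit function of the Faltings height of the variety defined by the algebraic relations among the weights. We prove the same result for the sum of dilates $\lambda_0\cdot A+\dots+\lambda_k\cdot A$ of a finite set, where the sharp constant had been determined for algebraic weights. In particular, for transcendental $\alpha$, the minimum of $|A+\alpha\cdot A|$ over sets of size $n$ is $n\exp\bigl((\sqrt2+o(1))\sqrt{\log n}\bigr)$. The proof uses a variational argument to turn slow growth in one step into slow growth under iteration. A valuation of maximal rank then reduces the iterated problem to the Brunn--Minkowski inequality. Iterated sums of a fair coin show that all the constants are optimal.
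\end{abstract}

\section{Introduction}

Fix nonzero complex weights $\lambda=(\lambda_0,\dots,\lambda_k)$, where $k\ge1$. For a discrete complex random variable $X$ with independent copies $X_0,\dots,X_k$, and for a finite set $A\subset\C$, put
\[
T_\lambda X=\lambda_0X_0+\dots+\lambda_kX_k,\qquad
T_\lambda A=\lambda_0\cdot A+\dots+\lambda_k\cdot A,
\]
where $s\cdot A=\{sa:a\in A\}$. How much must $T_\lambda$ increase the entropy of $X$, or the size of $A$? We use natural logarithms throughout.

For $\lambda=(1,1)$ the answers resemble the entropy power inequality and the Brunn--Minkowski inequality on the line: entropy increases by at least $\frac12\log2-o(1)$, and cardinality by a factor $2-o(1)$. For other weights, arithmetic enters. The answer for $(1,\alpha)$ with $\alpha$ algebraic involves all the conjugates of $\alpha$. For $(1,\pi)$ the gain is unbounded, although it is far smaller than the input entropy.

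We answer both questions for all weights. The order of the gain depends only on a transcendence degree, and its leading constant is given by a height in the sense of Arakelov geometry. In this description, the half bit of the discrete entropy power inequality is the height of the point $(1:1)$.

\subsection{Prior work}

Tao proved that $H(X_0+X_1)\ge H(X)+\frac12\log2-o(1)$ as $H(X)\to\infty$ in torsion-free abelian groups \cite{Tao}. Gavalakis, Goh and Kontoyiannis obtained the analogue in prime cyclic groups \cite{GGK}. Wang extended both results to summands with different distributions, with explicit errors \cite{Wang}, and that paper is our starting point. Liu proved Tao's monotonicity conjecture \cite{Liu}, which gives the sharp gain $\frac12\log(k+1)$ for $k+1$ equal weights.

Unequal weights have been studied mainly for sets. Bukh proved that $|T_\lambda A|\ge(\sum_i|\lambda_i|-o(1))|A|$ for coprime integer weights \cite{Bukh}. Krachun and Petrov conjectured the sharp factor for $A+\alpha\cdot A$ with $\alpha$ algebraic, and established it for algebraic integers \cite{KP1,KP2}. Conlon and Lim then determined the sharp factor for every tuple of algebraic weights \cite{CLalg}.

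The transcendental problem goes back to Konyagin and \L aba \cite{KL}. They showed that $|A+\alpha\cdot A|/|A|$ tends to infinity, and their paper contains examples in which it is $\exp(O(\sqrt{\log|A|}))$. After improvements by Schoen and Sanders \cite{Schoen,Sanders}, Conlon and Lim proved a lower bound $\exp(c\sqrt{\log|A|})$ for some $c>0$ \cite{CLtr}. This left the constant in the exponent undetermined. For general weights of transcendence degree at least two, we know of no earlier determination even of the power of $\log|A|$.

\subsection{Our results}

Let $F=\Q(\lambda_1/\lambda_0,\dots,\lambda_k/\lambda_0)$, let $t$ be its transcendence degree over $\Q$, and put $d=t+1$. The homogeneous integer polynomials vanishing at $\lambda$ define a subscheme $\mathcal V_\lambda$ of $\mathbf P^k_\Z$ of dimension $d$. For $r\in\{1,2\}$, let $\hgt_r(\lambda)$ be its height with respect to the $\ell^r$ norm $|\cdot|_r$ on $\C^{k+1}$, without normalization by the degree. Thus $\hgt_2$ is the Faltings height; we recall the definitions in Section~\ref{sec:prelim}. Put
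\[
c_r(\lambda)=\left(\frac{\hgt_r(\lambda)}{d!}\right)^{1/d}.
\]

\begin{theorem}\label{thm:main}
For every tuple $\lambda$ of at least two nonzero complex numbers,
\begin{align}
\liminf_{H(X)\to\infty}\frac{H(T_\lambda X)-H(X)}{H(X)^{t/(t+1)}}&=(t+1)\,c_2(\lambda),\label{eq:main-ent}\\
\liminf_{|A|\to\infty}\frac{\log|T_\lambda A|-\log|A|}{(\log|A|)^{t/(t+1)}}&=(t+1)\,c_1(\lambda).\label{eq:main-set}
\end{align}
Here $X$ ranges over discrete complex random variables of finite entropy, and $A$ over finite subsets of $\C$. Both constants are positive.
\end{theorem}

The constants also have an elementary description. If $B$ is a uniform random sign, the proof gives
\begin{equation}\label{eq:orbit}
c_2(\lambda)=\lim_{m\to\infty}\frac{H(T_\lambda^mB)^{1/d}}m,\qquad
c_1(\lambda)=\lim_{m\to\infty}\frac{(\log|T_\lambda^m\{0,1\}|)^{1/d}}m.
\end{equation}
So the theorem says that, asymptotically, no input grows more slowly than the iterates of a single coin.

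When $t=0$ and the weights are scaled to lie in the number field $F$, the heights are
\begin{equation}\label{eq:point}
\hgt_r(\lambda)=\sum_{\sigma:F\to\C}\log|\sigma(\lambda)|_r-\log\operatorname{Norm}(\mathfrak a),
\end{equation}
where $\mathfrak a$ is the fractional ideal generated by the weights. In this case \eqref{eq:main-set} is the theorem of Conlon and Lim \cite{CLalg}, for which we obtain a proof that does not use Freiman's theorem. At the other extreme we have the following explicit bounds.

\begin{corollary}\label{cor:trans}
If $\alpha\in\C$ is transcendental, then
\[
\min_{|A|=n}|A+\alpha\cdot A|=n\exp\left((\sqrt2+o(1))\sqrt{\log n}\right),
\]
and $H(X_0+\alpha X_1)\ge H(X)+(1-o(1))\sqrt{H(X)}$, where the coefficient $1$ is optimal. More generally, if $\lambda_0=1$ and $\lambda_1,\dots,\lambda_k$ are algebraically independent, then
\[
c_1(\lambda)^{k+1}=2\,c_2(\lambda)^{k+1}=\frac1{k!}\sum_{j=2}^{k+1}\frac1j.
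\]
\end{corollary}

Integer weights make sense in every abelian group, and give a weighted form of the half-bit bounds of \cite{Tao,GGK}.

\begin{corollary}\label{cor:int}
Let $\lambda_0,\dots,\lambda_k$ be fixed nonzero integers with greatest common divisor $1$. Then
\[
H(\lambda_0X_0+\dots+\lambda_kX_k)\ge H(X)+\frac12\log(\lambda_0^2+\dots+\lambda_k^2)-o(1)
\]
in torsion-free abelian groups as $H(X)\to\infty$, and in $\F_p$ as $\min\{H(X),\log p-H(X)\}\to\infty$.
\end{corollary}

\subsection{Technique overview}

A single application of $T_\lambda$ changes the entropy by a lower-order term, which a lossy structure theorem cannot resolve. After about $H(X)^{1/d}$ applications, the change is comparable to $H(X)$ and can be measured by coarse estimates. We therefore prove a sharp lower bound for many steps, and show that a counterexample for one step would violate it. This plan follows Ruzsa's treatment of sums with a fixed finite set in $\Z^d$ \cite{Ruzsa}.

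In the $m$-fold iterate, a monomial $\lambda^u$ multiplies $\binom mu$ independent copies of $X$. The law of the iterate is therefore almost invariant in Hellinger distance under $\lambda^u\xi$, for typical differences $\xi$ of values of $X$. By the triangle inequality, it is almost invariant under $f(\lambda)\xi$ for every integer form $f$ whose coefficients are somewhat smaller than $\binom mu^{1/2}$. The height counts the values of such forms. A valuation with values in $\Z^d$ turns the products $f(\lambda)\xi$ into a sumset, to which the Brunn--Minkowski inequality applies. This use of valuations comes from Okounkov \cite{Okounkov} and, in the arithmetic setting, from Yuan \cite{Yuan}.

The main difficulty is the passage from one step to many without losing a constant factor. We prove an analogue of Pl\"unnecke's inequality in which entropy itself, and not its exponential, plays the role of cardinality. If $H(T_\lambda X)<\kappa H(X)$, then a related variable $Z$ satisfies $H(T_\lambda^mZ)\le\kappa^mH(Z)$ for every $m$. The proof chooses an extremizer, as in the argument of Petridis \cite{Petridis}, and replaces intersections by conditioning on a sum. For sets, the hypothesis controls dependent summands as well. Couplings built from Pascal's rule then replace the $\ell^2$ height by the $\ell^1$ height.

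Section~\ref{sec:growth} proves the bound for many steps, and Section~\ref{sec:onestep} deduces the lower bounds in Theorem~\ref{thm:main}. Section~\ref{sec:optimal} gives the matching examples and the corollaries.

\section{Preliminaries}\label{sec:prelim}

Random variables are discrete and have finite entropy. We write $h_{\mathrm b}$ for the binary entropy function and $jA$ for the $j$-fold sumset of $A$. Independent $U,V,W$ in an abelian group satisfy $H(U+V)\ge H(U)$ and the inequality of Kaimanovich and Vershik \cite{KV},
\[
H(U+V+W)-H(U+V)\le H(U+W)-H(U).
\]
Thus successive copies of one variable add decreasing amounts of entropy. If $Y$ is a sum of independent variables, $N$ of which have the law of $Z$, and $Z$ is independent of $Y$, then
\begin{equation}\label{eq:increment}
H(Y+Z)-H(Y)\le H(Y)/N.
\end{equation}

For $Y$ with mass function $P$, put
\[
\delta_Y(\xi)=\Bigl(\sum_y\bigl(\sqrt{P(y)}-\sqrt{P(y-\xi)}\bigr)^2\Bigr)^{1/2}.
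\]
This function is even and subadditive, and it bounds the total variation distance between $Y$ and $Y+\xi$. If $Y,Z,Z'$ are independent and $Z,Z'$ have the same law, then
\begin{equation}\label{eq:hellinger}
\E\,\delta_Y(Z-Z')^2\le2\bigl(H(Y+Z)-H(Y)\bigr).
\end{equation}
Estimates of this kind are familiar for random walks \cite{BDKY}. To check \eqref{eq:hellinger}, let $v_z$ and $w$ be the square roots of the mass functions of $Y+z$ and $Y+Z$. The entropy difference is the average relative entropy of $Y+z$ with respect to $Y+Z$, so it is at least $\E\|v_Z-w\|_2^2$. Independence gives $\E\|v_Z-v_{Z'}\|_2^2\le2\E\|v_Z-w\|_2^2$.

We use two sumset inequalities. For finite nonempty sets, Pl\"unnecke's inequality \cite{Petridis} states that
\begin{equation}\label{eq:plunnecke}
|A+A'|\le K|A|\quad\Longrightarrow\quad|jA'|\le K^j|A|.
\end{equation}
For finite nonempty $\Gamma,\Sigma\subset\Z^d$, the Brunn--Minkowski inequality for $\Gamma+[0,1]^d$ and $\Sigma+[0,1]^d$ gives
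\begin{equation}\label{eq:bm}
|\Gamma+\Sigma+\{0,1\}^d|^{1/d}\ge|\Gamma|^{1/d}+|\Sigma|^{1/d}.
\end{equation}

We now recall the facts about heights. Let $I\subset\Z[z_0,\dots,z_k]$ be the prime ideal generated by the forms vanishing at $\lambda$. Then $\mathcal V_\lambda=\operatorname{Proj}(\Z[z]/I)$ is integral and flat over $\Z$, with function field $F$. Let $\widehat V\subset\C^{k+1}$ be the zero set of $I$. For large $n$, the sections of $\mathcal O(n)$ on $\mathcal V_\lambda$ are the integer forms of degree $n$ modulo $I$. We identify them with their values at $\lambda$.

Call a continuous function $N$ on $\C^{k+1}\setminus\{0\}$ a \emph{gauge} if $N(az)=|a|N(z)$, $N(\bar z)=N(z)\ge\max_i|z_i|$, and $\log N$ is plurisubharmonic. It defines the semipositive metric $|f(z)|/N(z)$ on $\mathcal O(1)$. The height $\hgt(\lambda;N)$ is the $d$-fold arithmetic self-intersection number of this metrized bundle on $\mathcal V_\lambda$, and $\hgt_r(\lambda)=\hgt(\lambda;|\cdot|_r)$. Self-intersection numbers are unchanged by birational pullback, and $\hgt(\lambda;N_j)\to\hgt(\lambda;N)$ whenever $N_j/N\to1$ uniformly \cite{BGS,Zhang}.

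The coordinate sections generate the bundle and have norm at most one, so the metrized bundle is nef. Put
\[
\mathcal B_n(N)=\bigl\{f(\lambda):f\text{ is an integer form of degree }n,\ |f|\le N^n\text{ on }\widehat V\setminus\{0\}\bigr\}.
\]
The arithmetic Hilbert--Samuel formula, in the version for nef bundles due to Moriwaki \cite{Moriwaki}, states that for every smooth gauge
\begin{equation}\label{eq:HS}
\log|\mathcal B_n(N)|=\frac{\hgt(\lambda;N)}{d!}\,n^d+o(n^d).
\end{equation}

For $u\in\Z_{\ge0}^{k+1}$ with $|u|=\sum_iu_i=q$, let $\binom qu$ be the multinomial coefficient. Define
\[
z^{[q]}=\Bigl(\tbinom qu z^u\Bigr)_{|u|=q},\qquad N_q(z)=|z^{[q]}|_2^{1/q}.
\]
For $q\ge1$ the function $N_q$ is a smooth gauge. Since $|z^{[q]}|_1=|z|_1^q$, we have
\begin{equation}\label{eq:gauges}
N_q(z)\le|z|_1\le\tbinom{q+k}k^{1/(2q)}N_q(z).
\end{equation}
The map $z\mapsto z^{[q]}$ is a morphism of projective spaces over $\Z$, because the powers $z_i^q$ are among its coordinates. The ratios of the entries of $\lambda^{[q]}$ generate $F$, so it maps $\mathcal V_\lambda$ birationally onto $\mathcal V_{\lambda^{[q]}}$. It pulls $\mathcal O(1)$ with the $\ell^2$ metric back to $\mathcal O(q)$ with the metric defined by $N_q$. Hence $\hgt_2(\lambda^{[q]})=q^d\hgt(\lambda;N_q)$, and \eqref{eq:gauges} yields
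\begin{equation}\label{eq:l2l1}
\lim_{q\to\infty}\frac{c_2(\lambda^{[q]})}q=c_1(\lambda).
\end{equation}

\section{Growth under iteration}\label{sec:growth}

Multiplying all the weights by one nonzero number changes neither the entropies nor the heights. In this section we assume $\lambda_0=1$, so that every weight lies in $F$.

\subsection{Small forms and a valuation}

For a form $f=\sum_{|u|=n}a_uz^u$, the Bombieri norm is given by $\|f\|^2=\sum_u|a_u|^2/\binom nu$. It satisfies
\begin{equation}\label{eq:bombieri}
\|fg\|\le\|f\|\,\|g\|,\qquad
\sup_{|z|_2=1}|f(z)|\le\|f\|\le\tbinom{n+k}k^{1/2}\sup_{|z|_2=1}|f(z)|.
\end{equation}
The first two inequalities follow from Cauchy--Schwarz. The last holds because $\|f\|^2$ is $\binom{n+k}k$ times the mean of $|f|^2$ on the unit sphere. Since $\|z_0z_1\|=2^{-1/2}$, we can shrink a norm exponentially at a linear cost in the degree. Put
\[
\mathcal S_n=\{f(\lambda):f\text{ is an integer form of degree }n,\ \|f\|\le1\}.
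\]
Multiplication by $z_0$ shows that $\mathcal S_n\subset\mathcal S_{n+1}$.

\begin{lemma}\label{lem:count}
We have $\log|\mathcal S_n|=(c_2(\lambda)^d+o(1))\,n^d$.
\end{lemma}

\begin{proof}
Write $\mathcal B_n=\mathcal B_n(|\cdot|_2)$. By \eqref{eq:bombieri}, $\mathcal S_n\subset\mathcal B_n$, so \eqref{eq:HS} gives the upper bound.

For the lower bound we use a standard extension argument; compare the appendix of \cite{Bost}. Fix $\varepsilon>0$, and let $\Omega$ be the open unit ball of $\C^{k+1}$. By Cartan's Theorem~B, restriction of holomorphic functions from $\Omega$ to the reduced analytic set $\widehat V\cap\Omega$ is a surjection of Fr\'echet spaces. The open mapping theorem gives $C_\varepsilon$ such that every holomorphic function bounded by $1$ on $\widehat V\cap\Omega$ has an extension bounded by $C_\varepsilon$ on $\{|z|_2\le e^{-\varepsilon}\}$.

Apply this to an integer form $f$ representing an element of $\mathcal B_n$, and let $g$ be the homogeneous part of degree $n$ of the extension. Then $g=f$ on the cone $\widehat V$, and $|g|\le C_\varepsilon e^{\varepsilon n}$ on the unit sphere. Averaging $g(z)$ with $\overline{g(\bar z)}$, we may assume that $g$ has real coefficients.

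The ideal $I\otimes\C$ is radical, so $f-g$ lies in the real span of the degree-$n$ part $I_n$ of $I$. This span has a basis consisting of monomial multiples of fixed generators of $I$, and these have bounded norm. Rounding the coordinates of $f-g$ in that basis gives an integer form $f'\in f+I_n$ with $\|f'-g\|=O(n^k)$. Thus $\|f'\|\le e^{2\varepsilon n}$ for large $n$, uniformly in $f$. With $j=\lceil6\varepsilon n\rceil$, we have $\|(z_0z_1)^jf'\|\le1$. Consequently $\lambda_1^j\cdot\mathcal B_n\subset\mathcal S_{n+2j}$. By \eqref{eq:HS} and monotonicity,
\[
\liminf_{n\to\infty}n^{-d}\log|\mathcal S_n|\ge(1+12\varepsilon)^{-d}c_2(\lambda)^d.
\]
Let $\varepsilon\to0$.
\end{proof}

The next lemma converts cardinalities in $F$ into cardinalities in $\Z^d$. For $E\subset F$, we abbreviate $\nu(E\setminus\{0\})$ to $\nu(E)$.

\begin{lemma}\label{lem:val}
There are a prime $\ell$ and a surjective homomorphism $\nu:F^\times\to\Z^d$ with the following properties.
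\begin{enumerate}
\item[(a)] Every finite $A\subset F$ satisfies $|A|\le\ell^{|\nu(A-A)|}$.
\item[(b)] If $\xi_1,\dots,\xi_L\in F^\times$ have distinct images under $\nu$, then the $\ell^L$ sums $\sum_ia_i\xi_i$ with $a_i\in\{0,\dots,\ell-1\}$ are distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a regular closed point on a variety over $\Q$ with function field $F$. Its residue field $K$ is a number field. Expansion in local parameters $y_1,\dots,y_t$ embeds the local ring in $K[[y_1,\dots,y_t]]$. Taking lexicographically least terms, and extending to quotients, assigns to each $x\in F^\times$ an exponent in $\Z^t$ and a leading coefficient in $K^\times$. Every such pair occurs. When $t=0$, we simply have $K=F$.

Choose a prime $\ell$ that splits completely in $K$, and a prime $\mathfrak l$ of $K$ above it. Let $\nu(x)$ be the exponent of $x$ followed by the $\mathfrak l$-adic order of its leading coefficient. This is a valuation onto the lexicographically ordered group $\Z^d$, with residue field $\F_\ell$.

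For (a), suppose $|A|\ge2$ and let $\gamma=\min\nu(A-A)$. The relation $\nu(x-y)>\gamma$, with $\nu(0)=\infty$, divides $A$ into at most $\ell$ classes. The nonzero differences within a class have valuations in $\nu(A-A)\setminus\{\gamma\}$, so induction applies. For (b), every integer $a$ with $0<|a|<\ell$ has $\nu(a)=0$. The nonzero terms in the difference of two of the sums therefore have distinct valuations and cannot cancel.
\end{proof}

Take $2^d$ elements of $F^\times$ whose valuations form $\{0,1\}^d$. Clear their denominators, homogenize to a common degree, and multiply by a large power of $z_0z_1$. This gives an integer $n_0$ and a set $Q\subset F^\times$ such that
\begin{equation}\label{eq:cube}
\begin{gathered}
\nu(Q)\text{ is a translate of }\{0,1\}^d,\\
Q\subset\{g(\lambda):g\text{ is an integer form of degree }n_0,\ \|g\|\le1/2\}.
\end{gathered}
\end{equation}
Products of $j$ elements of $Q$ take $(j+1)^d$ distinct valuations. Choose one product for each valuation. The resulting sums in Lemma~\ref{lem:val}(b) are values of forms of norm at most $\ell(j+1)^d2^{-j}$. For large $j$ we get $|\mathcal S_{jn_0}|\ge\ell^{(j+1)^d}$, and so $c_2(\lambda)>0$.

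\subsection{The entropy of an iterate}

\begin{proposition}\label{prop:growth}
Fix $\lambda$ and $C>0$. Let $Z$ be a complex random variable with $H(Z)\ge1$ that takes at most $\exp(Cm^d)$ values. Then, uniformly in $Z$ as $m\to\infty$,
\[
H(T_\lambda^mZ)^{1/d}\ge H(Z)^{1/d}+(c_2(\lambda)-o(1))\,m.
\]
\end{proposition}

\begin{proof}
Since $F$ is infinite, there is an $F$-linear map $\C\to F$ that is injective on the support of $Z$. Applying it preserves $H(Z)$ and does not increase $H(T_\lambda^mZ)$, so we may assume that $Z$ takes values in $F$. We may also assume $H(T_\lambda^mZ)\le(C^{1/d}+c_2(\lambda))^dm^d$, since otherwise there is nothing to prove.

Put $j=\lfloor\sqrt m\rfloor$, $n=m-2j$ and $\varepsilon=2^{-j/5}$. Note that $\varepsilon$ decays faster than any power of $m$. Let $Y=\lambda_1^{-j}T_\lambda^mZ$, so that $H(Y)=H(T_\lambda^mZ)=O(m^d)$. With independent copies $Z_w$ of $Z$,
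\[
Y=\lambda_1^{-j}\sum_{w\in\{0,\dots,k\}^m}\lambda_{w_1}\cdots\lambda_{w_m}Z_w.
\]
Consider the words beginning with $j$ blocks, each equal to $01$ or $10$. They show that, for $|u|=n$, at least $2^j\binom nu$ summands of $Y$ have the law of $\lambda^uZ$. Define
\[
\rho(\xi)=\Bigl(\sum_{|u|=n}\tbinom nu\,\delta_Y(\lambda^u\xi)^2\Bigr)^{1/2}.
\]
This is again even and subadditive. For independent copies $Z,Z'$, \eqref{eq:increment} and \eqref{eq:hellinger} give
\[
\E\rho(Z-Z')^2\le2^{1-j}\tbinom{n+k}kH(Y)\le\varepsilon^4
\]
when $m$ is large. Choose $x_0$ with $\E\rho(Z-x_0)^2\le\varepsilon^4$, and let $A$ be the set of values $x$ of $Z$ with $\rho(x-x_0)\le\varepsilon$. Then $\Prob(Z\notin A)\le\varepsilon^2$, and hence
\[
H(Z)\le\log2+\log|A|+\varepsilon^2Cm^d<\log|A|+1.
\]
In particular $|A|\ge2$. By Lemma~\ref{lem:val}(a), the nonempty set $\Gamma=\nu(A-A)$ satisfies
\begin{equation}\label{eq:gamma}
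|\Gamma|\log\ell\ge H(Z)-1.
\end{equation}

Let $\xi\in A-A$, and let $f=\sum_ua_uz^u$ be an integer form of degree $n$ with $\|f\|\le1$. Subadditivity and Cauchy--Schwarz give
\begin{equation}\label{eq:invariance}
\delta_Y(f(\lambda)\xi)\le\sum_u|a_u|\,\delta_Y(\lambda^u\xi)\le\|f\|\,\rho(\xi)\le2\varepsilon.
\end{equation}
Put $L=\min\{|\Gamma+\nu(\mathcal S_n)|,m^{d+1}\}$, and choose $L$ nonzero products $f(\lambda)\xi$ with distinct valuations. Let $U$ be independent of $Y$ and uniform on the $\ell^L$ sums supplied by Lemma~\ref{lem:val}(b). By \eqref{eq:invariance}, the total variation distance between $Y$ and $Y+U$ is at most $\eta=2\ell L\varepsilon$. Every point probability of $Y+U$ is at most $\ell^{-L}$. The values of $Y$ with probability greater than $2\ell^{-L}$ therefore have total mass at most $2\eta$. Since $\eta L\to0$, for large $m$ we obtain
\[
H(Y)\ge(1-2\eta)(L\log\ell-\log2)\ge L\log\ell-1.
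\]
The bound $H(Y)=O(m^d)$ excludes $L=m^{d+1}$. Thus
\begin{equation}\label{eq:lowerY}
H(Y)+1\ge|\Gamma+\nu(\mathcal S_n)|\log\ell.
\end{equation}

Finally, let $\Sigma=\nu(\mathcal S_{n-n_0}-\mathcal S_{n-n_0})$. Lemmas~\ref{lem:count} and~\ref{lem:val}(a) give $|\Sigma|\log\ell\ge(c_2(\lambda)^d-o(1))m^d$. By \eqref{eq:bombieri} and \eqref{eq:cube}, multiplying $\mathcal S_{n-n_0}-\mathcal S_{n-n_0}$ by any element of $Q$ gives a subset of $\mathcal S_n$. So $\nu(\mathcal S_n)$ contains a translate of $\Sigma+\{0,1\}^d$. Combining \eqref{eq:bm}, \eqref{eq:gamma} and \eqref{eq:lowerY} yields
\[
(H(Y)+1)^{1/d}\ge(H(Z)-1)^{1/d}+(c_2(\lambda)-o(1))\,m,
\]
which proves the proposition.
\end{proof}

\section{From one step to many}\label{sec:onestep}

\subsection{A variable whose iterates grow slowly}

The following lemma is the source of the sharp constants. Its proof compares an extremizer with its conditional laws given a sum, a device used in \cite{GN,GGMT}. The step that glues optimal couplings resembles the tensorization argument for reverse Brascamp--Lieb inequalities in \cite{LCCV}. Recall that $\lambda^{[1]}=\lambda$.

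\begin{lemma}\label{lem:var}
Let $A\subset\C$ be finite and nonempty, let $\kappa>1$ and $\sigma>0$, and let $q$ be a positive integer. Suppose that one of the following holds:
\begin{enumerate}
\item[(i)] $q=1$, and some $A$-valued variable $X$ satisfies $H(T_\lambda X)\le\kappa H(X)-\sigma$;
\item[(ii)] $\log|T_\lambda A|\le\kappa\log|A|-\sigma$.
\end{enumerate}
Put $J=(q+1)^{k+1}$. Then there is a variable $Z$ with values in the sumset $JA$ such that
\[
H(Z)\ge\frac\sigma{\kappa-1},\qquad
H(T_{\lambda^{[q]}}^mZ)\le\kappa^{qm}H(Z)\quad\text{for all }m\ge0.
\]
\end{lemma}

\begin{proof}
Let $G=(\Z/(q+1)\Z)^{k+1}$, with standard generators $e_0,\dots,e_k$. For $\mathbf x=(x_g)_{g\in G}\in\C^G$, put $L_g\mathbf x=\sum_i\lambda_ix_{g+e_i}$. A \emph{family} is a tuple $\mu=(\mu_g)_{g\in G}$ of finitely supported probability laws on $\C$. A coupling of $\mu$ is a random vector $\mathbf X$ with these marginals. In case (i) we allow only the independent coupling, and in case (ii) we allow all couplings. Define
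\[
\overline H(\mu)=\frac1J\sum_gH(\mu_g),\qquad
\Phi(\mu)=\max_{\mathbf X}\frac1J\sum_gH(L_g\mathbf X),\qquad
\phi(\mu)=\kappa\overline H(\mu)-\Phi(\mu),
\]
where the maximum is over allowed couplings.

The families supported on $A$ form a compact set. The function $\phi$ is continuous on it, because a small change in the marginals can be realized by altering each coordinate of a coupling with small probability. Let $\mu$ maximize $\phi$ on this set. Then $\phi(\mu)\ge\sigma$, as we see by testing the constant family with the law of $X$ in case (i), and with the uniform law on $A$ in case (ii).

We claim that every family $\beta$, whatever its support, satisfies
\begin{equation}\label{eq:monotone}
\phi(\beta*\mu)\ge\phi(\beta),
\end{equation}
where convolution is taken coordinatewise. Let $\mathbf S$ be a coupling attaining $\Phi(\beta*\mu)$. For each value $\mathbf s$ of $\mathbf S$, let $\mu^{\mathbf s}_g$ be the law of $V$ given $U+V=s_g$, where $(U,V)$ has law $\beta_g\otimes\mu_g$. The family $\mu^{\mathbf s}$ is supported on $A$. Given $\mathbf S=\mathbf s$, sample $\mathbf V$ from a coupling attaining $\Phi(\mu^{\mathbf s})$, and put $\mathbf U=\mathbf S-\mathbf V$.

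The conditional law of $V_g$ given $\mathbf S$ depends only on $S_g$, so $(U_g,V_g)$ has law $\beta_g\otimes\mu_g$. In case (i), these pairs are also independent as $g$ varies. In either case, $\mathbf U$ and $\mathbf V$ are allowed couplings of $\beta$ and $\mu$. For each $g$,
\[
H(L_g\mathbf S)+H(L_g\mathbf V\mid\mathbf S)\le H(L_g\mathbf S,L_g\mathbf V)\le H(L_g\mathbf U)+H(L_g\mathbf V).
\]
Averaging this inequality and the identity $H(S_g)+H(V_g\mid S_g)=H(U_g)+H(V_g)$ gives
\begin{align*}
\Phi(\beta*\mu)+\E\,\Phi(\mu^{\mathbf S})&\le\Phi(\beta)+\Phi(\mu),\\
\overline H(\beta*\mu)+\E\,\overline H(\mu^{\mathbf S})&=\overline H(\beta)+\overline H(\mu).
\end{align*}
Hence $\phi(\beta*\mu)-\phi(\beta)\ge\phi(\mu)-\E\,\phi(\mu^{\mathbf S})$. The right side is nonnegative by maximality, which proves \eqref{eq:monotone}.

The function $\phi$ is invariant under shifting the index $g$, and under dilating all the laws by the same nonzero number. So \eqref{eq:monotone} also holds with any shifted and dilated copy of $\mu$ in place of $\mu$. By induction, every nonempty convolution of such copies has $\phi\ge\sigma$.

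Let $Z$ have the law obtained by convolving all $J$ laws $\mu_g$. It takes values in $JA$, and the constant family with its law is the convolution of all shifts of $\mu$. Call a variable $Y$ \emph{generated} if it has the law of a nonempty sum of independent nonzero dilates of $Z$. Identifying $Y$ with the constant family having its law, we have shown that
\begin{equation}\label{eq:generated}
\Phi(Y)\le\kappa H(Y)-\sigma\qquad\text{for every generated }Y.
\end{equation}
The independent coupling gives $\Phi(Z)\ge H(T_\lambda Z)\ge H(Z)$, so $H(Z)\ge\sigma/(\kappa-1)$.

Now let $Y$ be generated, and let $(Y_g)_{g\in G}$ be independent copies of it. For $0\le j\le q$, put
\[
Y^{(j)}_g=\sum_{|u|=j}\tbinom ju\lambda^uY_{g+u}.
\]
The indices $u$ in this sum are distinct in $G$. Thus each $Y_g^{(j)}$ has the law of $T_{\lambda^{[j]}}Y$, which is generated; for $j=0$ this means the law of $Y$. Pascal's rule gives $L_g\mathbf Y^{(j)}=Y_g^{(j+1)}$ for $j<q$. Each coupling $\mathbf Y^{(j)}$ with $j<q$ is allowed, since in case (i) only $j=0$ occurs. By \eqref{eq:generated},
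\[
H(T_{\lambda^{[j+1]}}Y)\le\Phi(T_{\lambda^{[j]}}Y)\le\kappa H(T_{\lambda^{[j]}}Y)\qquad(0\le j<q).
\]
It follows that $H(T_{\lambda^{[q]}}Y)\le\kappa^qH(Y)$. Apply this successively to the generated variables $Y=T_{\lambda^{[q]}}^mZ$.
\end{proof}

\subsection{Restricting the support}

To use Lemma~\ref{lem:var}(i), we need a set $A$ that carries most of the mass of $X$ and has small sumsets. The following variant of the Balog--Szemer\'edi--Gowers argument provides one. We state it over any field so that it also applies in $\F_p$.

\begin{lemma}\label{lem:trunc}
Let $X$ and the nonzero weights $\lambda_i$ take values in a field. Put $M=H(X)$ and $\Delta=H(T_\lambda X)-M$. Let $0<\eta\le1/30$ and $W=(\Delta+2)/\eta$. There is a finite set $A$ such that
\[
|A|\ge\tfrac12e^{M-W},\qquad|A-A|\le4e^{M+3W},
\]
and such that the variable $X_A$, obtained by conditioning $X$ on $X\in A$, satisfies
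\[
H(X_A)\ge(1-14\eta)(M-W)-\log2,\qquad
H(T_\lambda X_A)-H(X_A)\le\frac{\Delta+h_{\mathrm b}(12\eta)}{(1-12\eta)^{k+1}}.
\]
\end{lemma}

\begin{proof}
Let $S=\lambda_0X_0+\lambda_1X_1$, so that $M\le H(S)\le M+\Delta$. For a variable $V$ with mass function $P_V$, write $\imath(V)=-\log P_V(V)$. Conditioning on $X_1$ shows that $\E[P_S(S)/P_X(X_0)]\le1$. Hence $\E(\imath(X_0)-\imath(S))_+\le1$, and
\[
\E|\imath(S)-\imath(X_0)|\le\Delta+2=\eta W.
\]
The same holds for $X_1$. Since $X_0,X_1$ are independent,
\[
\E|\imath(X)-M|\le\E|\imath(X_0)-\imath(X_1)|\le2\eta W,\qquad\E|\imath(S)-M|\le3\eta W.
\]
Let $D=\{s:P_S(s)\ge e^{-M-W}\}$ and $E=\{x:P_X(x)\le e^{-M+W}\}$. Then $|D|\le e^{M+W}$, $\Prob(S\notin D)\le3\eta$ and $\Prob(X\notin E)\le2\eta$.

Let $A$ consist of the values $x$ of $X$ for which $\Prob(\lambda_0x+\lambda_1X_1\in D)\ge3/4$. By Markov's inequality, $\theta=\Prob(X\notin A)\le12\eta$. Thus $\Prob(X\in A\cap E)\ge1-14\eta\ge1/2$. This gives the lower bound on $|A|$. It also gives the lower bound on
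\[
H(X_A)=\E[\imath(X)\mid X\in A]+\log(1-\theta).
\]

For $x,y\in A$, with probability at least $1/2-2\eta\ge1/4$ we have $X_1\in E$ and both $\lambda_0x+\lambda_1X_1$ and $\lambda_0y+\lambda_1X_1$ in $D$. So $\lambda_0(x-y)$ has at least $e^{M-W}/4$ representations as a difference of elements of $D$. Therefore $|A-A|\le4e^{W-M}|D|^2\le4e^{M+3W}$.

Finally, condition $T_\lambda X$ on all the indicators of $X_i\in A$. On each branch, its entropy is at least the conditional entropy of $X_0$. On the branch where every $X_i$ lies in $A$, it equals $H(T_\lambda X_A)$. Averaging gives
\[
M+\Delta\ge M-h_{\mathrm b}(\theta)+(1-\theta)^{k+1}\bigl(H(T_\lambda X_A)-H(X_A)\bigr),
\]
which proves the last assertion.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:main}]
We treat \eqref{eq:main-ent} and \eqref{eq:main-set} together. Write $M=H(X)$ in the first case and $M=\log|A|$ in the second. Suppose that along a sequence with $M\to\infty$, the increment in the numerator is at most $bM^{1-1/d}$, where $b\ge0$ is fixed. Fix $b'>b$, and put
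\[
\kappa=1+b'M^{-1/d},\qquad\sigma=\tfrac12(b'-b)M^{1-1/d}.
\]

In the entropy case, take $q=1$ and apply Lemma~\ref{lem:trunc} with $\eta=M^{-1/(2d)}$. Then $W=o(M)$, so $\log|A|$, $\log|A-A|$ and $H(X_A)$ are all $(1+o(1))M$. Moreover,
\[
H(T_\lambda X_A)-H(X_A)\le(b+o(1))M^{1-1/d}.
\]
Thus $X_A$ satisfies hypothesis (i) of Lemma~\ref{lem:var} for large $M$. In the set case, fix any $q\ge1$; hypothesis (ii) holds directly.

In both cases $\log|JA|\le(1+o(1))M$. This follows from \eqref{eq:plunnecke}, applied to $A$ and $-A$ in the first case, and to $\lambda_0\cdot A$ and $\lambda_1\cdot A$ in the second. The variable $Z$ of Lemma~\ref{lem:var} therefore takes at most $e^{(1+o(1))M}$ values. It also has $H(Z)\ge(b'-b)M/(2b')\ge1$ for large $M$.

Fix $\tau>0$ and take $m=\lfloor\tau M^{1/d}\rfloor$. The tuple $\lambda^{[q]}$ has the same value of $d$ as $\lambda$, and Proposition~\ref{prop:growth} applies to it with $C=2\tau^{-d}$. Comparing with Lemma~\ref{lem:var}, we find
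\[
(c_2(\lambda^{[q]})-o(1))\,m\le(\kappa^{qm/d}-1)H(Z)^{1/d}\le(e^{qb'\tau/d}-1)(1+o(1))M^{1/d}.
\]
Letting $M\to\infty$ gives $\tau c_2(\lambda^{[q]})\le e^{qb'\tau/d}-1$. Now let $\tau\to0$ and $b'\to b$ to obtain
\[
b\ge\frac{d\,c_2(\lambda^{[q]})}q.
\]
In the entropy case this is $b\ge d\,c_2(\lambda)$. In the set case it holds for every $q$, and \eqref{eq:l2l1} gives $b\ge d\,c_1(\lambda)$.
\end{proof}

\section{Optimality and explicit constants}\label{sec:optimal}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
Assume $\lambda_0=1$, and let
\[
A_m=T_\lambda^m\{0,1\}=\Bigl\{\sum_{|u|=m}a_u\lambda^u:a_u\in\Z,\ 0\le a_u\le\tbinom mu\Bigr\}.
\]
The forms in this description are bounded by $|z|_1^m$. Hence $A_m\subset\mathcal B_m(N)$, where $N$ is the smooth gauge on the right of \eqref{eq:gauges}. Applying \eqref{eq:HS} and then letting $q\to\infty$ gives
\[
\log|A_m|\le(c_1(\lambda)^d+o(1))\,m^d.
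\]

For a uniform random sign $B$, we have $T_\lambda^mB=f(\lambda)$, where the coefficient of $z^u$ in $f$ is a sum of $\binom mu$ independent signs. Thus $\E\|f\|^2=\binom{m+k}k$. With probability at least $1-1/m$, we have $\|f\|^2\le m\binom{m+k}k$. On this event $\lambda_1^jf(\lambda)\in\mathcal S_{m+2j}$, for a fixed $j=O(\log m)$. The whole support of $T_\lambda^mB$ has size $|A_m|$. Lemma~\ref{lem:count} now gives
\[
H(T_\lambda^mB)\le\log2+\log|\mathcal S_{m+2j}|+\frac{\log|A_m|}m\le(c_2(\lambda)^d+o(1))\,m^d.
\]

Let $x_m$ denote $\log|A_m|$ or $H(T_\lambda^mB)$, and let $c$ be the corresponding constant. The sequence $x_m$ is nondecreasing. It tends to infinity because some monomial occurs with unbounded multiplicity. Since $\limsup x_m^{1/d}/m\le c$, there is a subsequence along which $x_{m+1}^{1/d}-x_m^{1/d}\le c+o(1)$. Along it,
\[
x_{m+1}-x_m\le(dc+o(1))\,x_m^{1-1/d}.
\]
This proves equality in \eqref{eq:main-ent} and \eqref{eq:main-set}. The lower bounds give $x_{m+1}^{1/d}-x_m^{1/d}\ge c-o(1)$ along the full sequence, which also proves \eqref{eq:orbit}. Finally, $c_2(\lambda)>0$ was shown after \eqref{eq:cube}, and \eqref{eq:orbit} implies $c_1(\lambda)\ge c_2(\lambda)$.
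\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trans}]
For algebraically independent weights, the monomials $\lambda^u$ with $|u|=m$ are linearly independent over $\Q$. A sum of $N$ independent signs has entropy $\frac12\log N+O(1)$. Hence both $\log|A_m|$ and $2H(T_\lambda^mB)$ equal $\sum_u\log\binom mu+O(m^k)$. By Stirling's formula, $\log\binom mu=mH(u/m)+O(\log m)$, where $u/m$ is regarded as a probability vector. There are $(1+o(1))m^k/k!$ indices $u$, and the mean entropy of a uniformly random probability vector on $k+1$ points is $\sum_{j=2}^{k+1}1/j$. The stated constants follow from \eqref{eq:orbit}. For $k=1$ they give $2c_1=\sqrt2$ and $2c_2=1$.

It remains to attain the set bound at every size $n$. For positive integers $m,s$, let
\[
A_{m,s}=\Bigl\{\sum_{j=0}^ma_j\alpha^j:a_j\in\Z,\ 0\le a_j\le s\tbinom mj\Bigr\}.
\]
Then $A_{m,s}+\alpha\cdot A_{m,s}=A_{m+1,s}$, and $|A_{m,s}|$ is within a constant factor of $s^{m+1}\prod_j\binom mj$. For $m\le s\le3m$, it follows that
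\[
\log|A_{m,s}|=\frac{m^2}2+O(m\log m),\qquad
\frac{|A_{m+1,s}|}{|A_{m,s}|}\asymp\frac{s(m+1)^m}{m!}=e^{m+O(\log m)}.
\]
Given large $n$, take the largest $m$ with $|A_{m,m}|\le n$, and then the least $s\ge m$ with $|A_{m,s}|\ge n$. Since $|A_{m,3m}|\asymp3^m|A_{m,m}|$ exceeds $|A_{m+1,m+1}|$, we have $s\le3m$. Increasing $s$ by one in this range multiplies the size by $O(1)$, so $|A_{m,s}|=O(n)$. Any $n$-element subset $A$ of $A_{m,s}$ satisfies $|A+\alpha\cdot A|\le ne^{m+O(\log m)}$, and $m\sim\sqrt{2\log n}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:int}]
By \eqref{eq:point}, $c_2(\lambda)=\frac12\log\sum_i\lambda_i^2$. The support of a variable in a torsion-free abelian group generates a countable torsion-free group, which embeds additively in $\C$. So the first statement follows from \eqref{eq:main-ent}.

In $\F_p$ we use the rectification theorem of Green and Ruzsa \cite{GR}. For fixed $K$ and $j$, every $A\subset\F_p$ with $|A-A|\le K|A|$ and sufficiently small density is Freiman isomorphic of order $j$ to a set of integers. That is, there is a bijection to a set of integers that preserves and reflects equalities between $j$-term sums.

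We may assume $\Delta=H(T_\lambda X)-H(X)\le c_2(\lambda)$. The weights are nonzero in $\F_p$ because $p\to\infty$. Fix $0<\eta\le1/30$ and apply Lemma~\ref{lem:trunc}. Now $W$ is bounded, so $|A-A|=O(|A|)$, $|A|/p\to0$ and $H(X_A)\to\infty$. An isomorphism of order $j=\sum_i|\lambda_i|$ preserves $H(X_A)$. It also preserves $H(T_\lambda X_A)$, since an equality of two weighted sums becomes an equality of two $j$-term sums when the negative terms are moved across. The integer case gives
\[
\frac{\Delta+h_{\mathrm b}(12\eta)}{(1-12\eta)^{k+1}}\ge c_2(\lambda)-o(1).
\]
Letting $\eta\to0$ completes the proof.
\end{proof}

\section{Discussion}

The assumption of a common distribution is what makes the weights matter. For arbitrary independent summands, each weight can be absorbed into its variable, and one returns to the setting of \cite{Wang}. Unlike that paper, we give no explicit error terms. It would be interesting to find the second term in the expansion when $t\ge1$, and to decide whether near-extremizers must resemble the sets of small sections used in Section~\ref{sec:optimal}.

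Two features of the proof limit its scope. First, Lemma~\ref{lem:var} uses the fact that dilation by one weight commutes with the others. It therefore does not settle the corresponding problem for sums of noncommuting linear images \cite{CLlin}. Second, the valuation in Lemma~\ref{lem:val} has no counterpart in $\F_p$, and our rectification step needs fixed weights. For dense distributions in $\F_p$ with weights that vary with $p$, one expects the deficit $\log p-H(X)$ to take over the role of $H(X)$. We do not know whether the same heights give the sharp constants there.

\begin{thebibliography}{99}\small

\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, Disorder, entropy and harmonic functions, \emph{Ann. Probab.} 43 (2015).

\bibitem{Bost} J.-B. Bost, Germs of analytic varieties in algebraic varieties: canonical metrics and arithmetic algebraization theorems, in \emph{Geometric Aspects of Dwork Theory}, de Gruyter, 2004.

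\bibitem{BGS} J.-B. Bost, H. Gillet and C. Soul\'e, Heights of projective varieties and positive Green forms, \emph{J. Amer. Math. Soc.} 7 (1994).

\bibitem{Bukh} B. Bukh, Sums of dilates, \emph{Combin. Probab. Comput.} 17 (2008).

\bibitem{CLlin} D. Conlon and J. Lim, Sums of linear transformations, arXiv:2203.09827.

\bibitem{CLtr} D. Conlon and J. Lim, Sums of transcendental dilates, \emph{Bull. Lond. Math. Soc.} 55 (2023).

\bibitem{CLalg} D. Conlon and J. Lim, Sums of algebraic dilates, preprint, 2025.

\bibitem{GGK} L. Gavalakis, M. K. Goh and I. Kontoyiannis, Entropy lower bounds and sum-product phenomena, arXiv:2604.20233.

\bibitem{GN} Y. Geng and C. Nair, The capacity region of the two-receiver Gaussian vector broadcast channel with private and common messages, \emph{IEEE Trans. Inform. Theory} 60 (2014).

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, On a conjecture of Marton, \emph{Ann. of Math.} 201 (2025).

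\bibitem{GR} B. Green and I. Z. Ruzsa, Sets with small sumset and rectification, \emph{Bull. Lond. Math. Soc.} 38 (2006).

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983).

\bibitem{KL} S. Konyagin and I. \L aba, Distance sets of well-distributed planar sets for polygonal norms, \emph{Israel J. Math.} 152 (2006).

\bibitem{KP1} D. Krachun and F. Petrov, On the size of $A+\lambda A$ for algebraic $\lambda$, \emph{Mosc. J. Comb. Number Theory} 12 (2023).

\bibitem{KP2} D. Krachun and F. Petrov, Tight lower bound on $|A+\lambda A|$ for algebraic integer $\lambda$, preprint, 2023.

\bibitem{LCCV} J. Liu, T. A. Courtade, P. Cuff and S. Verd\'u, A forward-reverse Brascamp--Lieb inequality: entropic duality and Gaussian optimality, \emph{Entropy} 20 (2018).

\bibitem{Liu} Z. Liu, Shannon's problem on the monotonicity of entropy and a conjecture of Tao, arXiv:2609.00399.

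\bibitem{Moriwaki} A. Moriwaki, Continuity of volumes on arithmetic varieties, \emph{J. Algebraic Geom.} 18 (2009).

\bibitem{Okounkov} A. Okounkov, Brunn--Minkowski inequality for multiplicities, \emph{Invent. Math.} 125 (1996).

\bibitem{Petridis} G. Petridis, New proofs of Pl\"unnecke-type estimates for product sets in groups, \emph{Combinatorica} 32 (2012).

\bibitem{Ruzsa} I. Z. Ruzsa, Sums of finite sets, in \emph{Number Theory: New York Seminar 1991--1995}, Springer, 1996.

\bibitem{Sanders} T. Sanders, On the Bogolyubov--Ruzsa lemma, \emph{Anal. PDE} 5 (2012).

\bibitem{Schoen} T. Schoen, Near optimal bounds in Freiman's theorem, \emph{Duke Math. J.} 158 (2011).

\bibitem{Tao} T. Tao, Sumset and inverse sumset theory for Shannon entropy, \emph{Combin. Probab. Comput.} 19 (2010).

\bibitem{Wang} H. Wang, Sharp high-entropy bounds for sums of independent discrete random variables, arXiv:2609.21459.

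\bibitem{Yuan} X. Yuan, On volumes of arithmetic line bundles, \emph{Compos. Math.} 145 (2009).

\bibitem{Zhang} S. Zhang, Small points and adelic metrics, \emph{J. Algebraic Geom.} 4 (1995).

\end{thebibliography}

\end{document}
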